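\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\ip}[1]{\langle #1\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}

\title{Quasi-polynomial complexity of gapped ground states\\ for spin chains with power-law interactions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The ground state of a gapped spin chain with finite-range interactions can be computed in polynomial time. We determine whether this remains true for summable power-law couplings $|i-j|^{-\alpha}$. For $1<\alpha<2$ it does not, unless the randomized exponential time hypothesis fails: no algorithm handles chains of length $n$ in time $\exp\big(o(\log^3 n/(\log\log n)^{10})\big)$. This holds even for classical chains with a constant gap and translation-invariant two-body terms, whose ground states carry no entanglement. We also give an algorithm that computes a matrix product approximation of the ground state of any gapped quantum chain with such couplings in $\exp(O(\log^3 n))$ operations, so the exponent $3$ is optimal. For $\alpha\ge 2$ the exponent drops to $1+o(1)$. Both bounds are obtained from the multipole expansion of the off-diagonal blocks of the interaction matrix.
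\end{abstract}

\section{Introduction}

Methods based on matrix product states (MPS), above all the density matrix renormalization group (DMRG) \cite{White,Schollwock}, are the standard tools for computing ground states in one dimension. They are routinely applied to systems in which all pairs of sites interact, such as chains of trapped ions \cite{Defenu}. This work concerns Hamiltonians on $(\C^q)^{\otimes n}$ of the form
\begin{equation}\label{eq:H}
H=\sum_{i=1}^n h_i+\sum_{i=1}^{n-1}h_{i,i+1}+\sum_{1\le i<j\le n}\frac{1}{(j-i)^{\alpha}}\sum_{c=1}^{\kappa}A_i^{(c)}B_j^{(c)},
\end{equation}
where $h_i$, $h_{i,i+1}$, $A_i^{(c)}$, $B_j^{(c)}$ are Hermitian operators of norm at most one that act on the indicated sites. We assume $\alpha>1$, which keeps the interaction strength per site bounded. The question is how much time is needed to compute the ground state when it is unique and separated by a constant spectral gap.

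Without the last sum in \eqref{eq:H}, the answer is known. The ground state satisfies an area law \cite{Hastings,AKLV}, and Landau, Vazirani, and Vidick \cite{LVV} showed that it can be computed in polynomial time; see also \cite{Huang,ALVV}. The constant gap is essential. With an inverse polynomial gap, finding the ground state is NP-hard even if it is an MPS \cite{SCV}.

For long-range interactions, the available results on ground states concern their entanglement. Kuwahara and Saito \cite{KS} proved an area law for $\alpha>2$, together with the existence of MPS approximations of quasi-polynomial bond dimension. Kim et al.\ \cite{SIE} reduced this to a polynomial bond dimension, again for $\alpha>2$, which places the problem in NP. They single out as a central open question whether long-range systems can be simulated in polynomial rather than quasi-polynomial time, and thus belong to the same complexity class as short-range systems. More recently, Kim and Kuwahara \cite{KK} bounded the entanglement for Kac-normalized couplings, which for chains means $\alpha<1$, and an area law for finite-range interactions in two dimensions was proved in \cite{OpenAI}. None of these results provides an algorithm for the ground state. For $1<\alpha\le 2$, we are aware of neither a subexponential algorithm nor a hardness result.

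In this paper, we determine the complexity of the problem for $1<\alpha<2$, up to a power of $\log\log n$ in the exponent. Our main result, Theorem~\ref{thm:lower}, excludes the running time
\[
\exp\big(o(\log^3 n/(\log\log n)^{10})\big)
\]
under the randomized exponential time hypothesis. In particular, the theorem of Landau, Vazirani, and Vidick does not extend to all summable power laws. The hard instances have product ground states, so no entanglement bound can remove this obstruction. Theorem~\ref{thm:upper} shows that $\exp(O(\log^3n))$ operations suffice for every gapped Hamiltonian of the form \eqref{eq:H}. The same algorithm needs only $n^{O((\log\log n)^2)}$ operations for $\alpha=2$ and polynomially many for $\alpha>2$, so the restriction $\alpha<2$ in the lower bound is necessary.

The exponent $3$ has a simple origin. The interaction across a cut involves $\log n$ length scales. For $\alpha<2$, a typical scale has about $\log n$ multipole moments whose effect exceeds the gap, and each of them matters to about $\log n$ binary digits. The algorithm enumerates these $\log^3n$ bits. For the lower bound we show that nearly as many bits can be transmitted across all cuts of a long stretch of the chain simultaneously.

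Section~\ref{sec:prelim} fixes the setting and recalls the multipole expansion. In Section~\ref{sec:lowrank}, we derive the low-rank approximations of the ground state on which the algorithm relies. The algorithm itself is given in Section~\ref{sec:alg}. Section~\ref{sec:hard}, which can be read independently of Sections~\ref{sec:lowrank} and~\ref{sec:alg}, contains the construction of hard instances.

\section{Power-law chains and matrix product states}\label{sec:prelim}

\subsection{Gapped chains}

We fix integers $q\ge2$ and $\kappa\ge 1$, a rational number $\alpha>1$, and $0<\Delta\le1$. Unless stated otherwise, $C$, $c$, and the constants in $O(\cdot)$ are positive, depend only on these parameters, and may change from line to line.

\begin{definition}[gapped chain]
A \emph{gapped chain} is a Hamiltonian \eqref{eq:H} with smallest eigenvalue $E_0$ and a corresponding unit eigenvector $\Omega$ such that
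\begin{equation}\label{eq:gap}
H-E_0\succeq\Delta\,(I-\Omega\Omega^*).
\end{equation}
\end{definition}

We write $\ip{X}=\ip{\Omega,X\Omega}$. The dependence of our upper bounds on $\alpha$ is described by the function
\begin{equation}\label{eq:Phi}
\Phi(x)=\begin{cases}x^2,&1<\alpha<2,\\ \log^2x,&\alpha=2,\\ 1,&\alpha>2,\end{cases}\qquad x\ge2 .
\end{equation}

\subsection{Matrix product states}

The \emph{cut} $i$ separates the first $i$ tensor factors from the others. The squared Schmidt coefficients of a vector at a cut are called its \emph{Schmidt weights}. A vector is an MPS of bond dimension $D$ if its Schmidt rank is at most $D$ at every cut.

In the upper bounds we count arithmetic operations and, as is customary, charge $\mathrm{poly}(D)$ operations for the singular value decomposition of a $D\times D$ matrix. The following tasks then take $\mathrm{poly}(n,D)$ operations \cite{Schollwock}: computing the inner product of two MPS, applying a sum of $\mathrm{poly}(n)$ Kronecker products to an MPS, and truncating its Schmidt decomposition at a cut. Such a truncation does not increase the Schmidt rank at any other cut.

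\subsection{Multipole expansion of the interaction}

A low-rank approximation of an off-diagonal block of the interaction matrix turns the corresponding part of $H$ into a short sum of Kronecker products. This observation underlies the compressed operator formats of \cite{LinTong,CKS}. We need it for the dyadic expansion of the fast multipole method \cite{GR}, with the size of each term recorded.

\begin{lemma}\label{lem:multipole}
Let $\mathcal I,\mathcal I'$ be intervals of sites with $\varrho=\min\mathcal I'-\max\mathcal I\ge1$. The terms of $H$ that couple $\mathcal I$ to $\mathcal I'$ sum to $\sum_\nu v_\nu F_\nu\otimes G_\nu$, where every index $\nu$ has a scale $l\ge0$ and an order $k\ge0$, and:
\begin{enumerate}[(i)]
\item $\varrho/2<2^l\le n$, and each pair $(l,k)$ occurs at most $C$ times;
\item $0\le v_\nu\le C\,2^{(2-\alpha)l-k}$;
\item each of $F_\nu$ and $G_\nu$ is $2^{-l-1}$ times a sum of at most $2^{l+1}$ Hermitian single-site operators of norm at most one, on distinct sites of $\mathcal I$ and $\mathcal I'$, respectively.
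\end{enumerate}
\end{lemma}

\begin{proof}
Put $x=\max\mathcal I+1-i\ge1$ and $y=j-\max\mathcal I\ge\varrho$, so that $j-i=x+y-1$. The pairs $(x,y)$ are partitioned into the rectangles $\{2^l\le y<2^{l+1},\,x<2^{l+1}\}$ and $\{2^l\le x<2^{l+1},\,y<2^l\}$. On the first, with $y_0=3\cdot2^{l-1}$,
\[
(x+y-1)^{-\alpha}=\sum_{k\ge0}\binom{-\alpha}{k}3^{-k}y_0^{-\alpha}\Big(\frac{y_0}{x-1+y_0}\Big)^{\alpha+k}\Big(\frac{y-y_0}{2^{l-1}}\Big)^k .
\]
The last two factors have modulus at most one, and $|\binom{-\alpha}{k}|3^{-k}\le C2^{-k}$. The second rectangle is treated in the same way with $x$ and $y$ exchanged. If $\varrho=1$, the nearest-neighbor term is expanded in a Hermitian product basis, which gives $O(1)$ further indices with $l=k=0$.
\end{proof}

We will also use the centered operators $X_\nu=2^{(l+1)/2}(F_\nu-\ip{F_\nu})$ and $Y_\nu=2^{(l+1)/2}(G_\nu-\ip{G_\nu})$, with weights $w_\nu=2^{-l-1}v_\nu\le C2^{(1-\alpha)l-k}$. Up to operators that act on $\mathcal I$ alone or on $\mathcal I'$ alone, the coupling equals
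\begin{equation}\label{eq:centered}
\sum_\nu w_\nu X_\nu\otimes Y_\nu .
\end{equation}
We have $\|X_\nu\|^2,\|Y_\nu\|^2\le2^{l+3}$, and summing geometric series gives
\begin{equation}\label{eq:weights}
\sum_\nu w_\nu\le C\varrho^{1-\alpha},\qquad \sum_\nu w_\nu\min\{T^2,2^{l+3}\}\le C\,\Phi(T)\quad\text{for }T\ge2 .
\end{equation}

\section{Low-rank approximation of gapped ground states}\label{sec:lowrank}

For $\alpha\le2$, the norm of the interaction across a cut can grow with $n$, and the results of \cite{KS,SIE} do not apply. In this section we show that $\Omega$ nevertheless has low-rank approximations, both in norm and in energy. We shift $H$ so that $E_0=0$.

\subsection{Fluctuations of the multipole moments}

A gap limits the fluctuations of sums of single-site operators \cite{KAAV}. The use of this fact to control long-range couplings is central to \cite{KK}. We prove the version we need with the iteration of Aida and Stroock \cite{AS}.

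\begin{lemma}\label{lem:fluct}
Let $X=\sum_if_i(a_i-\ip{a_i})$, where $a_i$ is Hermitian, acts on site $i$, and satisfies $\|a_i\|\le1$, and where the $f_i$ are real with $\sum_if_i^2\le1$. Then $\ip{X^2\mathbf 1_{|X|>T}}\le Ce^{-cT}$ for all $T\ge0$. In particular, this holds for $X_\nu$ and $Y_\nu$.
\end{lemma}

\begin{proof}
Let $|\theta|\le1$, $\psi=e^{\theta X/2}\Omega$, and $Z(\theta)=\ip{e^{\theta X}}=\|\psi\|^2$. Since $e^{\theta X/2}He^{-\theta X/2}\psi=0$,
\[
\ip{\psi,H\psi}=\Big\langle\psi,\Big(H-\tfrac12e^{\theta X/2}He^{-\theta X/2}-\tfrac12e^{-\theta X/2}He^{\theta X/2}\Big)\psi\Big\rangle .
\]
Expanding in commutators, a term $h$ supported on sites $i,j$ contributes an operator of norm at most $\|h\|\big(\cosh(\theta(|f_i|+|f_j|))-1\big)\le C\theta^2\|h\|(f_i^2+f_j^2)$. As $\alpha>1$, these bounds sum to at most $C\theta^2$. By \eqref{eq:gap},
\[
\Delta\big(Z(\theta)-Z(\theta/2)^2\big)\le C\theta^2Z(\theta),
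\]
and hence $\log Z(\theta)\le2\log Z(\theta/2)+C\theta^2$ for $|\theta|\le c$. We iterate this inequality and use $2^k\log Z(2^{-k}\theta)\to\theta\ip{X}=0$. This gives $Z(\pm c)\le C$, from which the claim follows.
\end{proof}

\subsection{The largest Schmidt weight}

The next lemma adapts the optimization over nested filters from \cite[Section~3]{OpenAI}. We include a proof because our blocks have internal Hamiltonians without any locality. The von Neumann entropy is denoted by $S$.

\begin{lemma}\label{lem:filter}
Consider finite-dimensional blocks $0,\dots,s$ with $s\ge4$, and let $D$ be the product of the dimensions of the blocks $1,\dots,s-1$. Let $H'=\sum_{j=0}^sH'_j+\sum_{j=1}^sV_j$, where $H_j'$ is Hermitian and acts on block $j$. Suppose that each $V_j$ has the form $\sum_\nu X'_\nu\otimes Y'_\nu$ with Hermitian factors on the blocks $j-1$ and $j$ and $\sum_\nu\|X'_\nu\|\|Y'_\nu\|\le\Lambda$. Let $\Omega'$ be a unit eigenvector of $H'$ with eigenvalue $E'$, and let $\lambda'$ be its largest Schmidt weight between block $0$ and the rest. Then there is a unit vector $\phi$, with reduced density matrix $\rho_1$ on block $0$, such that
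\[
\ip{\phi,H'\phi}\le E'+16\Lambda/s,\qquad S(\rho_1)\le\tfrac14\log(1/\lambda')+2\log D+1 .
\]
\end{lemma}

\begin{proof}
Let $\mathcal A_j$ be the union of the blocks $0,\dots,j-1$, with dimension $d_j$, and put $\theta=s\big(\frac14\log(1/\lambda')+\log D+1\big)$. For $a\in[0,2/s]$ and invertible operators $L_j$ on $\mathcal A_j$, define
\[
\Psi=\log\|L_s\cdots L_1\Omega'\|+\theta a+\sum_{j=1}^s\Big(\frac{\epsilon}{d_j}\log|\det L_j|-(1+\epsilon)\log\|L_j\|_{1/a}\Big),
\]
where $\|\cdot\|_p$ is the Schatten norm. At $a=0$ we have $\Psi\le0$. Let $e$ be a leading Schmidt vector of $\Omega'$ on block $0$. For $\epsilon=0$, $a=2/s$, and $L_j=ee^*\otimes I$, we get $\Psi\ge\frac12\log\lambda'+2\theta/s-2\log D=2$. Perturbing these $L_j$ to invertible operators and then fixing a small $\epsilon>0$, we obtain $\sup\Psi>0$.

The function $\Psi$ is invariant under scaling of each $L_j$. Under the normalization $\|L_j\|=1$, it tends to $-\infty$ as a determinant tends to zero. It therefore has a maximizer, and there $a>0$. Taking polar decompositions of $L_1,L_2,\dots$ in turn and absorbing each unitary factor into the next operator, we may assume $L_j=\sigma_j^a$ for invertible density matrices $\sigma_j$. Put $L=L_s\cdots L_1$ and $\phi=L\Omega'/\|L\Omega'\|$, and let $\rho_j$ be the reduced density matrix of $\phi$ on $\mathcal A_j$.

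For Hermitian $Z$ on $\mathcal A_j$ and real $z$, replace $L_j$ by $e^{zZ}L_j$, and $L_k$ by $e^{zZ}L_ke^{-zZ}$ for all $k>j$. This replaces $L$ by $e^{zZ}L$. The differential of $\log\|L_k\|_{1/a}$ is $\re\tr(\sigma_k^{1-a}\,dL_k)$, which vanishes for $dL_k=[Z,L_k]$. Stationarity at $z=0$ thus gives
\begin{equation}\label{eq:stationary}
(1+\epsilon)\sigma_j=\rho_j+\epsilon I/d_j .
\end{equation}
The derivative of $\Psi$ with respect to $a$, for fixed $L_j$, equals $\theta-(1+\epsilon)\sum_jS(\sigma_j)$, and it is nonnegative because $a>0$. By \eqref{eq:stationary} and concavity, $S(\rho_j)\le S(\sigma_j)$. Hence $S(\rho_j)\le\theta/s$ for some $j$, and the entropy bound follows from $S(\rho_1)\le S(\rho_j)+\log D$.

For the energy, we start from $E'=\re\ip{\phi,LH'L^{-1}\phi}$. By \eqref{eq:stationary}, $L_k$ commutes with $\rho_k$, so conjugation by $L_k$ does not change the expectation in $\phi$ of an operator on $\mathcal A_k$. Now $H'_j$ commutes with $L_1,\dots,L_j$, and $V_j$ commutes with $L_1,\dots,L_{j-1}$. Removing the conjugations by $L_s,\dots,L_{j+1}$ in this order, we find
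\[
\ip{\phi,H'\phi}-E'=\sum_{j=1}^s\re\ip{\phi,(V_j-L_jV_jL_j^{-1})\phi}.
\]
Fix $j$. Let $p_\mu$ be the positive Schmidt weights of $\phi$ at the boundary of $\mathcal A_j$, and let $\tilde p_\mu$ be the corresponding eigenvalues of $\sigma_j$. In the Schmidt bases, a term $X\otimes Y$ of $V_j$ contributes
\[
\sum_{\mu,\mu'}\sqrt{p_\mu p_{\mu'}}\,\big(1-\cosh(a\log(\tilde p_\mu/\tilde p_{\mu'}))\big)X_{\mu\mu'}Y_{\mu\mu'} .
\]
By \eqref{eq:stationary}, $|\log(\tilde p_\mu/\tilde p_{\mu'})|\le u:=|\log(p_\mu/p_{\mu'})|$. Since $2a\le1$, we have $\cosh(au)-1\le4a^2\cosh(u/2)$. The modulus of the contribution is therefore at most
\[
2a^2\sum_{\mu,\mu'}(p_\mu+p_{\mu'})|X_{\mu\mu'}||Y_{\mu\mu'}|\le4a^2\|X\|\|Y\| .
\]
The sum of all contributions is at most $4a^2s\Lambda\le16\Lambda/s$.
\end{proof}

To apply Lemma~\ref{lem:filter} to \eqref{eq:H}, we cut off the multipole moments and add penalties that prevent the cutoff from creating new states of low energy.

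\begin{lemma}\label{lem:overlap}
At every cut, the largest Schmidt weight of $\Omega$ is at least a constant $\lambda_0>0$.
\end{lemma}

\begin{proof}
Let $s$, $T$, $R$ be constants to be chosen. Block $0$ consists of the sites to the left of the cut. It is followed by $s-1$ blocks of length $R$, and block $s$ contains the remaining sites. If there are too few sites for this, the Schmidt rank is at most $q^{sR}$ and the claim holds.

Write the coupling between each pair of blocks as in \eqref{eq:centered}. Let $\bar x=\max\{-T,\min\{x,T\}\}$ and $\pi(x)=x^2\mathbf 1_{|x|>T}$, so that $|xy-\bar x\bar y|\le\pi(x)+\pi(y)$ for real $x,y$. Define $\widetilde H$ by replacing each $X_\nu\otimes Y_\nu$ with
\[
\bar X_\nu\otimes\bar Y_\nu+\pi(X_\nu)\otimes I+I\otimes\pi(Y_\nu).
\]
Then $\widetilde H\succeq H$, and $\ip{\widetilde H}\le Cs^2e^{-cT}$ by Lemma~\ref{lem:fluct} and \eqref{eq:weights}. Next, obtain $H'$ from $\widetilde H$ by deleting the products $\bar X_\nu\otimes\bar Y_\nu$ for all nonadjacent pairs of blocks. By \eqref{eq:weights}, the deleted terms have total norm at most $Cs^2T^2R^{1-\alpha}$. With $\delta=Cs^2(e^{-cT}+T^2R^{1-\alpha})$, we arrive at
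\[
H'\succeq\Delta(I-\Omega\Omega^*)-\delta,\qquad\ip{H'}\le\delta .
\]
Lemma~\ref{lem:filter} applies to $H'$ and a ground state $\Omega'$ of $H'$, with $\Lambda=CT^2$ and $D\le q^{sR}$. Both $\xi=\Omega'$ and $\xi=\phi$ satisfy $\Delta(1-|\ip{\Omega,\xi}|^2)\le2\delta+CT^2/s$. Choosing $T=s^{1/4}$, then $s$ large, and finally $R$ large, we ensure that both vectors are within $1/10$ of $\Omega$ after adjusting phases.

By Markov's inequality, the Schmidt weights of $\phi$ that are at least $e^{-2S(\rho_1)}$ sum to at least $1/2$. The associated projector on block $0$ has rank at most $e^{2S(\rho_1)}$, and it maps both $\Omega$ and $\Omega'$ to vectors of norm at least $1/\sqrt2-1/5>1/2$. Hence both have largest Schmidt weight at least $\frac14e^{-2S(\rho_1)}$. Inserting this bound on $\lambda'$ into Lemma~\ref{lem:filter} gives $S(\rho_1)\le\frac12S(\rho_1)+C$. Thus $S(\rho_1)\le C$, and the bound for $\Omega$ proves the claim.
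\end{proof}

\subsection{Decay of the Schmidt weights}

For finite-range interactions, a gap forces the entanglement spectrum to concentrate \cite{AHS,OpenAI}. The following theorem uses Lemma~\ref{lem:fluct} to obtain such a statement for \eqref{eq:H}.

\begin{theorem}\label{thm:lowrank}
For every cut and $0<\eta\le1/8$, there is an orthogonal projector $Q$ on the sites to the right of the cut such that
\[
\|\Omega-Q\Omega\|\le\eta,\qquad\ip{Q\Omega,(H-E_0)Q\Omega}\le\eta^2,
\]
and the rank of $Q$ is at most $R(\eta):=\exp\big(C\log(1/\eta)\,\Phi(\log(1/\eta))\big)$.
\end{theorem}

\begin{proof}
Let $\Omega=\sum_\mu\sqrt{p_\mu}\,e_\mu\otimes f_\mu$ be a Schmidt decomposition, with $p_\mu=e^{-k_\mu}$. Let $P_u$ and $Q_u$ project onto the spans of those $e_\mu$ and $f_\mu$, respectively, for which $k_\mu\le u$. Since $P_u\Omega=Q_u\Omega$ and $H\Omega=0$,
\[
\mathcal E(u):=\ip{Q_u\Omega,HQ_u\Omega}=-\tfrac12\ip{[P_u,[Q_u,H]]}.
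\]
Operators that act on only one side of the cut drop out of the double commutator, so $H$ may be replaced by \eqref{eq:centered}. With $\Gamma_{\mu\mu'}=\sum_\nu w_\nu|\ip{e_\mu,X_\nu e_{\mu'}}||\ip{f_\mu,Y_\nu f_{\mu'}}|$, this gives
\[
0\le\mathcal E(u)\le\sum_{k_\mu\le u<k_{\mu'}}\sqrt{p_\mu p_{\mu'}}\,\Gamma_{\mu\mu'} .
\]
Put $g_\mu(u)=e^{-\max\{u-k_\mu,0\}/2}$ and $\tau(u)=\sum_\mu p_\mu g_\mu(u)$. When the last inequality is integrated over $[u,\infty)$, a pair $(\mu,\mu')$ contributes on an interval of length $v=k_{\mu'}-\max\{k_\mu,u\}$, if this is positive. As $v\sqrt{p_\mu p_{\mu'}}=p_\mu g_\mu(u)\,ve^{-v/2}\le p_\mu g_\mu(u)$, we obtain for $T\ge2$ that
\[
\int_u^\infty\mathcal E\le\frac12\sum_\nu w_\nu\sum_\mu p_\mu g_\mu(u)\big(\|X_\nu e_\mu\|^2+\|Y_\nu f_\mu\|^2\big)\le C\Phi(T)\tau(u)+Ce^{-cT}.
\]
The last step uses $X^2\preceq\min\{T^2,\|X\|^2\}I+X^2\mathbf 1_{|X|>T}$, Lemma~\ref{lem:fluct}, and \eqref{eq:weights}. The choice $T=C\log(8/\tau(u))$ yields
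\begin{equation}\label{eq:intE}
\int_u^\infty\mathcal E\le C\tau(u)\,\Phi\big(\log(8/\tau(u))\big).
\end{equation}

For $u\ge\log(1/\lambda_0)$, Lemma~\ref{lem:overlap} and \eqref{eq:gap} imply $\mathcal E(u)\ge\Delta\lambda_0\|\Omega-Q_u\Omega\|^2$. Integrating each $g_\mu$ explicitly, we conclude that
\[
\int_u^\infty\tau=\int_u^\infty\|\Omega-Q_{u'}\Omega\|^2\,du'+2\tau(u)\le C\tau(u)\,\Phi\big(\log(8/\tau(u))\big).
\]
Since $\tau$ is nonincreasing, it is at least halved when $u$ increases by $2C\Phi(\log(8/\tau(u)))$. For any small constant $c$, it follows that $\tau(u)\le c\eta^3$ for some $u=O\big(\log(1/\eta)\Phi(\log(1/\eta))\big)$. We choose $c$ so that the right-hand side of \eqref{eq:intE} is then at most $\eta^2$. Hence $\mathcal E(u')\le\eta^2$ for some $u'\in[u,u+1]$. The projector $Q=Q_{u'}$ has rank at most $e^{u'}$ and satisfies $\|\Omega-Q\Omega\|^2\le\tau(u)\le\eta^2$.
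\end{proof}

\section{Ground states via compressed environments}\label{sec:alg}

The algorithm sweeps from left to right. As in DMRG, the sites to the right of the current cut are replaced by a small environment. Since the correct environment is unknown, we enumerate a net of boundary data, in the spirit of \cite{AAI,LVV}.

\subsection{Enumeration of environments}

Fix the constants $\eta=\sqrt\Delta/100$ and $B=R(\eta)$. For $0<i<n$, let $Q_i$ be the projector from Theorem~\ref{thm:lowrank} at cut $i$, and write $Q_i=W_iW_i^*$ with an isometry $W_i$ defined on $\C^{b_i}$, where $b_i\le B$. At the two ends we set $W_0=\Omega$ and $W_n=1$. On $(\C^q)^{\otimes i}\otimes\C^{b_i}$, define
\[
\omega_i=(I\otimes W_i)^*\Omega,\qquad H_i=(I\otimes W_i)^*(H-E_0)(I\otimes W_i).
\]
Then $\omega_0=1$, $\omega_n=\Omega$, and
\begin{equation}\label{eq:Hi}
1-\eta^2\le\|\omega_i\|^2\le1,\qquad\ip{\omega_i,H_i\omega_i}\le\eta^2,\qquad H_i\succeq\Delta(I-\omega_i\omega_i^*).
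\end{equation}
These objects are used only in the analysis.

\begin{lemma}\label{lem:net}
For $n\ge8$ and $1\le i\le n$, one can enumerate a list $\mathcal K_i$ of $\exp\big(O(\log n\,\Phi(\log n))\big)$ Hermitian operators on spaces $(\C^q)^{\otimes i}\otimes\C^b$ with $b\le B$, each a sum of $\mathrm{poly}(n)$ Kronecker products, such that some $K_i\in\mathcal K_i$ satisfies $H_i\preceq K_i\preceq H_i+\eta^2$.
\end{lemma}

\begin{proof}
Let $H_{\le i}$ be the part of $H$ that acts on the first $i$ sites. By Lemma~\ref{lem:multipole},
\[
H_i=H_{\le i}\otimes I+I\otimes M_0+\sum_\nu F_\nu\otimes M_\nu
\]
with unknown Hermitian matrices of order $b_i$ that satisfy $\|M_0\|\le Cn$ and $\|M_\nu\|\le v_\nu$. Choose $\delta_\nu=c(l+1)^{-2}2^{-k/2}$ with $\sum_\nu\delta_\nu\le\eta^2/4$. If $v_\nu\le\delta_\nu$, we replace $M_\nu$ by zero. Otherwise we let it range over a grid of accuracy $\delta_\nu$ with at most $(Cv_\nu/\delta_\nu)^{B^2}$ points. We let $M_0$ range over a grid of accuracy $\eta^2/4$ with $n^{O(1)}$ points, and we add $\eta^2/2$ to each resulting operator. As $\|F_\nu\|\le1$, one of them has the required property.

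We have $\log_2(v_\nu/\delta_\nu)\le\beta_l-k/2$ with $\beta_l=(2-\alpha)l+2\log_2(l+1)+C$. Scale $l$ therefore contributes $O(1+\beta_l^2)$ to $\log|\mathcal K_i|$ if $\beta_l>0$, and nothing otherwise. The sum over $l\le\log_2n$ is $O(\log^3n)$ for $\alpha<2$, it is $O(\log n\,(\log\log n)^2)$ for $\alpha=2$, and it is $O(1)$ for $\alpha>2$.
\end{proof}

\subsection{Truncated gradient descent}

Let $\mathcal T_D$ denote the operation that keeps the $D$ largest Schmidt coefficients at each cut in turn. It may change a vector considerably. However, as observed in \cite{LVV}, it barely changes the inner product with a vector of much smaller rank, and this is all we need.

\begin{lemma}\label{lem:descent}
Consider a tensor product with at most $n$ cuts, an operator $0\preceq K\preceq M$, and a vector $\omega$ with $3/4\le\|\omega\|\le1$ and $\ip{\omega,K\omega}\le\delta$, where $\delta>0$. Put $\zeta=\delta/(32nM)$. Suppose that for each cut, $\omega$ is within $\zeta$ of a vector of norm at most one and Schmidt rank at most $R$ at that cut. Let $D\ge R/\zeta^2$, $\|\psi_0-\omega\|\le1/4$, and
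\begin{equation}\label{eq:descent}
\psi_{t+1}=\mathcal T_D\Big(\psi_t-\frac1{2M}K\psi_t\Big).
\end{equation}
Then there is $t\le M/\delta$ such that $\psi_t\ne0$ and $\ip{\psi_t,K\psi_t}\le16\delta\|\psi_t\|^2$.
\end{lemma}

\begin{proof}
No step increases the norm, so all vectors that occur have norm at most $2$. Write $g(\psi)=\ip{\psi,K\psi}$. From $\|K\psi\|^2\le Mg(\psi)$ and $2\re\ip{\omega,K\psi}\le g(\psi)+g(\omega)$, it follows that
\[
\Big\|\psi-\frac1{2M}K\psi-\omega\Big\|^2\le\|\psi-\omega\|^2-\frac{g(\psi)-2\delta}{4M}.
\]
A truncation at one cut removes from a vector $\psi$ an orthogonal component $\xi$ whose Schmidt coefficients are at most $2/\sqrt D$. Hence $|\ip{\xi,\omega}|\le2\sqrt{R/D}+2\zeta\le4\zeta$, and
\[
\|\psi-\xi-\omega\|^2=\|\psi-\omega\|^2-\|\xi\|^2+2\re\ip{\xi,\omega}\le\|\psi-\omega\|^2+8\zeta .
\]
Altogether, $\|\psi_{t+1}-\omega\|^2\le\|\psi_t-\omega\|^2-(g(\psi_t)-3\delta)/(4M)$. As long as $g(\psi_t)>4\delta$, the squared distance decreases by at least $\delta/(4M)$ per step. The first $t$ with $g(\psi_t)\le4\delta$ therefore satisfies $t\le M/\delta$ and $\|\psi_t-\omega\|\le1/4$. In particular, $\|\psi_t\|\ge1/2$.
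\end{proof}

Combining the two lemmas gives the upper bound announced in the introduction.

\begin{theorem}\label{thm:upper}
There is a deterministic algorithm that, given a gapped chain and $0<\varepsilon\le1/8$, computes a unit MPS $\psi$ with $\min_{|z|=1}\|\psi-z\Omega\|\le\varepsilon$ and $\ip{\psi,H\psi}\le E_0+\varepsilon$. With $x=\log(n/\varepsilon)$, it uses $\exp(O(x\,\Phi(x)))$ operations. For $1<\alpha<2$, this is $\exp(O(\log^3(n/\varepsilon)))$.
\end{theorem}

\begin{proof}
We may assume $n\ge8$. At stage $0$ we store the scalar $1$. At stage $i=1,\dots,n$ we store one unit MPS for each $K\in\mathcal K_i$, obtained as follows. We try all starting vectors $(I\otimes T)\psi$, where $\psi$ was stored at stage $i-1$, and $T$ belongs to a $1/10$-net of the contractions $\C^b\to\C^q\otimes\C^{b'}$ of the appropriate format. This net has constant size. From each starting vector we perform $\lceil M/\delta\rceil$ steps of \eqref{eq:descent} with $M=Cn$, $\delta=2\eta^2$, and $D=\lceil R(\zeta)/\zeta^2\rceil$. Among all nonzero iterates, we normalize and store one with the smallest Rayleigh quotient for $K$.

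We claim that the vector stored for $K_i$ is within $0.08$ of $\omega_i$, up to a phase. The corresponding statement at stage $0$ is trivial. For the induction step, the contraction $T=(I_q\otimes W_i)^*W_{i-1}$ satisfies
\[
\|(I\otimes T)\omega_{i-1}-\omega_i\|=\|(I\otimes W_i)^*(Q_{i-1}\Omega-\Omega)\|\le\eta,
\]
where $Q_0=\Omega\Omega^*$. The phase can be absorbed into $T$, so one of the starting vectors is within $0.1+0.08+\eta<1/4$ of $\omega_i$. At every cut $i'\le i$, the low-rank approximation of $\omega_i$ required in Lemma~\ref{lem:descent} is $(I\otimes W_i)^*Q\Omega$, with $Q$ from Theorem~\ref{thm:lowrank} for the cut $i'$ and accuracy $\zeta$. The other hypotheses follow from \eqref{eq:Hi} and Lemma~\ref{lem:net}. The vector $\psi$ stored for $K_i$ thus satisfies
\[
\Delta(1-|\ip{\omega_i,\psi}|^2)\le\ip{\psi,K_i\psi}\le32\eta^2 .
\]
Up to a phase, $\|\psi-\omega_i\|^2\le2-2|\ip{\omega_i,\psi}|\le64\eta^2/\Delta=0.08^2$, which proves the claim.

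Finally, we run \eqref{eq:descent} with $\delta=\Delta\varepsilon^2/32$ and the corresponding $D$, starting from each vector of stage $n$, for every $K=H-\widetilde E$ with $\widetilde E\in\delta\mathbb Z\cap[-Cn,Cn]$. We return the normalized iterate of lowest energy. For the grid point with $0\le E_0-\widetilde E<\delta$, Lemma~\ref{lem:descent} applies with $\omega$ equal to $\Omega$ times a phase. The output therefore has energy at most $E_0+\Delta\varepsilon^2/2$, and \eqref{eq:gap} gives the bound on the distance. The total cost is $\max_i|\mathcal K_i|^2\,\mathrm{poly}(n,D,1/\varepsilon)=\exp(O(x\Phi(x)))$.
\end{proof}

\section{Construction of hard instances}\label{sec:hard}

From now on, $1<\alpha<2$. We encode an optimization problem with almost $\log^3n$ binary variables in a gapped chain of length $n$. Starting from a problem with arbitrary couplings, we replace these couplings step by step with power-law couplings.

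\subsection{Charge systems}

The intermediate problems take the following form.

\begin{definition}[charge system]
A \emph{charge system} has variables $x_0,\dots,x_{M-1}\in\{0,1\}$, a finite set of \emph{colors} $c$, and an energy
\[
E(x)=h_*+\sum_uh_ux_u+\sum_{u<v}J_{uv}x_ux_v+\sum_c\sum_{u\ne v}\frac{e_u^cf_v^c}{|u-v|^\alpha}\,x_ux_v
\]
with real coefficients. We call $J_{uv}$ the \emph{direct couplings}, $e_u^c$ the \emph{sending charges}, and $f_u^c$ the \emph{receiving charges}, and we require $e_u^cf_u^c=0$ for all $u,c$.
\begin{enumerate}[(i)]
\item The system has \emph{size} $\sigma\ge1$ if $M$ and the moduli of all coefficients are at most $2^\sigma$.
\item Let $r(u)$ be the largest $v>u$ with $J_{uv}\ne0$, and $r(u)=u$ if there is none. The \emph{width} is the largest number of intervals $[u,r(u)]$ with a common point.
\end{enumerate}
\end{definition}

In a system of width at most $w$, greedy coloring from left to right assigns each variable to one of $w$ \emph{lanes} so that variables in the same lane have disjoint intervals $[u,r(u)]$.

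\begin{definition}[encoding]
A real function on a finite set is \emph{isolated} if it has a unique minimizer and all its other values exceed the minimum by at least $1$. A function $E'$ \emph{encodes} $E$ with scale $a\ge2$ if there is a map $\iota$ such that $|E'(\iota(x))-aE(x)|\le a/8$ for all $x$, and $E'(y)\ge\min E'+1$ for all $y$ outside the range of $\iota$.
\end{definition}

If $E'$ encodes $E$, then $|\min E'-a\min E|\le a/8$, and $E'$ is isolated whenever $E$ is. All constructions below are explicit, and a system of size $\sigma$ is produced in time $2^{O(\sigma)}$. The error estimates leave a constant margin, so the coefficients can be rounded to $O(\sigma)$ binary places.

\subsection{Sending and receiving multipoles}

The next lemma provides $m$ independent channels between two short intervals at unit distance. The associated charge distributions have $m$ vanishing moments and are therefore nearly invisible from further away. For an integer $K\ge1000$, a \emph{node set} consists of $4m$ points in $[0,1/K]$ with mutual distances at least $m^{-4}$. In this subsection and the next, the constants in $2^{O(m)}$ are absolute. In particular, they do not depend on $K$.

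\begin{lemma}\label{lem:shapes}
Every node set $Z$ carries signed measures $S^Z_k$ and $R^Z_k$, $0\le k<m$, such that the following holds for all node sets $Z,Z'$ and all $k,k'$.
\begin{enumerate}[(i)]
\item The point masses have modulus at most $2^{O(m)}m^{16m}$.
\item The integral $\iint|z+y-x|^{-\alpha}\,dS_k^Z(x)\,dR_{k'}^{Z'}(y)$ is within $2^{O(m)}K^{-m}$ of $\delta_{kk'}$ if $z=1$, and within $2^{O(m)}K^{-m}$ of zero if $|z|\ge K-1$.
\item If $|z|\ge8$, the integral of $|z-x|^{-\alpha}$ against $S_k^Z$ or $R_k^Z$ has modulus at most $2^{O(m)}|z|^{-m}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $m\le a<2m$, let $\mu_a(f)$ be the coefficient of $x^a$ in the polynomial of degree less than $4m$ that interpolates $f$ on $Z$. By Lagrange's formula, $\mu_a$ is a signed measure on $Z$ with point masses bounded by $2^{4m}m^{16m}$. We have $\mu_a(x^p)=\delta_{ap}$ for $p<4m$. A divided difference of order $i$ of $x^p$ on $[0,1/K]$ is at most $\binom piK^{i-p}$. Newton's formula therefore gives
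\begin{equation}\label{eq:highmoments}
|\mu_a(x^p)|\le\sum_i\binom pi\binom iaK^{a-p}\le3^pK^{a-p}\le(3/\sqrt K)^p\qquad\text{for }p\ge4m .
\end{equation}
Write $(1-x-y)^{-\alpha}=\sum_{p,p'}\gamma_{pp'}x^py^{p'}$, where $0<\gamma_{pp'}=(\alpha)_{p+p'}/(p!\,p'!)\le4^{p+p'}$ and $(\alpha)_p$ is the rising factorial. Let $\mu'_{a'}$ be the functionals belonging to $Z'$. Applying \eqref{eq:highmoments} term by term shows that, for $|z|\ge1$,
\begin{equation}\label{eq:pairing}
(\mu_a\otimes\mu'_{a'})\big(|z+y-x|^{-\alpha}\big)=\pm\gamma_{aa'}|z|^{-\alpha-a-a'}+\text{error},\qquad|\text{error}|\le2^{O(m)}K^{-2m}.
\end{equation}
For $z=1$, the sign is $(-1)^{a'}$.

We next show that $\Gamma=(\gamma_{aa'})_{m\le a,a'<2m}$ satisfies $\|\Gamma^{-1}\|\le2^{O(m)}$. From $1-x-y=(1-x)(1-y)-xy$, we get
\[
(1-x-y)^{-\alpha}=\sum_{j\ge0}\frac{(\alpha)_j}{j!}\,\frac{x^j}{(1-x)^{\alpha+j}}\,\frac{y^j}{(1-y)^{\alpha+j}} .
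\]
As $(\alpha)_j/j!\ge1$, this implies $(\gamma_{pp'})_{0\le p,p'<2m}\succeq LL^\top$, where $L$ is lower triangular with entries $L_{pj}=\binom{\alpha+p-1}{p-j}\le2^{p+1}$. The matrix $L$ represents the map $g\mapsto(1-x)^{-\alpha}g(x/(1-x))$ on truncated power series. The inverse map is $f\mapsto(1+x)^{-\alpha}f(x/(1+x))$, so $(L^{-1})_{pj}=(-1)^{p-j}L_{pj}$. Hence $LL^\top\succeq2^{-O(m)}I$, and the same lower bound holds for the principal submatrix $\Gamma$.

Now set $S_k^Z=\sum_a(\Gamma^{-1})_{m+k,a}\,\mu_a$ and $R_k^Z=(-1)^{m+k}\mu_{m+k}$. Then (i) is clear and (ii) follows from \eqref{eq:pairing}. For (iii), we use $|\mu_a(|z-x|^{-\alpha})|\le\sum_{p\ge m}(4/|z|)^p\le2(4/|z|)^m$.
\end{proof}

\subsection{Reduction of the width}

We now come to the main step. The values of $tmb$ variables are relayed along the chain on $t$ length scales, with $m$ multipoles per scale and $b$ bits per multipole.

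\begin{lemma}\label{lem:width}
There is an absolute constant $K$ with the following property. Let $m$ be a sufficiently large odd integer, $1\le b\le m$, and $1\le t\le m/\log_2m$. Then every charge system of size $m$, with at most $m$ colors and width at most $tmb$, is encoded by a charge system of size $O(m\log m)$ with $2K$ additional colors and width at most $tb+2$.
\end{lemma}

\begin{proof}
\emph{Layout.} Label the lanes by triples $(s,k,j)$ with $1\le s\le t$, $0\le k<m$, $0\le j<b$, and let $(s_u,k_u,j_u)$ be the lane of $u$. We call $s$ the \emph{level}. Put $\delta_s=m^{24(s-1)}$ and $\ell_s=m^4\delta_s$, so that $\delta_{s+1}=m^{20}\ell_s$ and $\ell_t\le2^{24m}$. The new system has $M\ell_t\le2^{25m}$ sites.

The variable $x_u$ is placed at site $u\ell_t$. It keeps its field and its charges, with the sending charges multiplied by $\ell_t^\alpha$. This reproduces exactly all terms of $E$ other than the direct couplings.

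Let $u$ have lane $(s,k,j)$. For each multiple $z$ of $\ell_s$ in $[u\ell_t,r(u)\ell_t]$, we give $u$ a \emph{slot at $z$}, which consists of the sites
\[
z+i\delta_s,\qquad 8m(kb+j)<i\le8m(kb+j+1).
\]
For $m\ge8K$, the slot lies in $(z,z+\ell_s/K]$. Slots of the same level are disjoint, because two variables with slots at the same $z$ have different lanes. Sites in slots of level $s$ are not multiples of $\ell_s$, whereas sites in slots of higher levels and the sites $u\ell_t$ are. Hence no site is used twice.

The first site of a slot is its \emph{head}, and the variable there is denoted by $y_u[z]$. Call a configuration \emph{regular} if it is constant on every slot and zero on all unused sites.

\emph{The target energy.} A \emph{hop} $(s,p)$ leads from $p\ell_s$ to $(p+1)\ell_s$. It \emph{carries} the variables of level $s$ that have slots at both of these points. For each hop and each $k$, define
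\[
A_k=\sum_u2^{j_u}y_u[p\ell_s],\qquad B_k=\sum_u2^{j_u}y_u[(p+1)\ell_s],
\]
where the sums extend over the carried variables with $k_u=k$. Their exponents $j_u$ are distinct, so $A_k=B_k$ holds only if the two sums agree bit by bit. Let $E^\circ$ be obtained from $E$ by replacing each $J_{uv}x_ux_v$ with $J_{uv}\,y_u[v\ell_t]\,x_v$ and adding
\begin{equation}\label{eq:penalty}
W\sum_u\big(x_u-y_u[u\ell_t]\big)^2+W\sum_{\text{hops}}\sum_k(A_k-B_k)^2,\qquad W=2^{3m}+3 .
\end{equation}
If $y_u[z]=x_u$ for all slots, then $E^\circ=E(x)$. Otherwise $E^\circ\ge E(x)+3$. We realize all new terms by fields and direct couplings, except for the cross terms $-2WA_kB_k$ in \eqref{eq:penalty}.

\emph{Charges.} The hop $(s,p)$ receives the color $(p\bmod K,\pi)$, where $\pi\in\{0,1\}$ is opposite to the parity of the integer nearest to $p/m^{20}$. Within a slot of level $s$ at $z$, the $4m$ sites of parity $\pi$ become a node set after subtracting $z$ and dividing by $\ell_s$. For every variable $u$ carried by the hop, we place on these sites the sending charges $-2W\ell_s^\alpha2^{j_u}S_{k_u}$ in its slot at $p\ell_s$, and the receiving charges $2^{j_u}R_{k_u}$ in its slot at $(p+1)\ell_s$. Consecutive hops have different colors, so no site sends and receives in the same color.

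Consider a regular configuration, a sending slot, and a receiving slot of the same color. There are $2^{O(m)}$ such pairs, and all prefactors of $S_k$ and $R_k$ are bounded by $2^{O(m)}$. We distinguish three cases.
\begin{enumerate}[(a)]
\item If both belong to the same hop, Lemma~\ref{lem:shapes}(ii) with $z=1$ shows that they contribute their share of $-2W\sum_kA_kB_k$, up to an error $2^{O(m)}K^{-m}$.
\item If they belong to different hops $(s,p)$ and $(s,p')$, then $p\equiv p'\pmod K$ and $|p'+1-p|\ge K-1$. By Lemma~\ref{lem:shapes}(ii), the contribution has modulus at most $2^{O(m)}K^{-m}$.
\item Suppose that one belongs to a hop $(s,p)$ and the other to a hop of higher level. A site charged by the latter has the form $gm^{20}\ell_s$ with an integer $g$. Since $m$ is odd, $g\equiv\pi\pmod 2$. By the choice of $\pi$, we have $|gm^{20}-p|\ge m^{20}/2$. Thus the site has distance at least $m^{20}\ell_s/3$ from both ends of the hop $(s,p)$. We apply Lemma~\ref{lem:shapes}(iii) on the lower level and Lemma~\ref{lem:shapes}(i) on the higher level. The contribution has modulus at most $2^{O(m)}m^{16m}m^{-20m}$.
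\end{enumerate}
On regular configurations, the energy constructed so far thus differs from $E^\circ$ by at most $2^{O(m)}(K^{-m}+m^{-4m})$. This is at most $1/16$ if we choose first $K$ and then $m$ large enough.

To enforce regularity, we add $W'y$ for each unused variable $y$, and $W'(y-y_u[z])^2$ for each variable $y$ in the slot of $u$ at $z$. Here $W'=2^{O(m\log m)}$ exceeds by $2$ the difference between the maximum and the minimum of all previous terms together. After multiplying the energy by $2$, we obtain an encoding of $E$ with scale $2$ and size $O(m\log m)$.

\emph{Width.} The left endpoint of every direct coupling in the new system is a head or a site $v\ell_t$. The interval of a head lies in the stretch reserved for the $b$ slots with the same $s$, $z$, and $k$. On each level these stretches are disjoint, so a point lies in at most $tb$ intervals of heads. The intervals of the sites $v\ell_t$ lie in the disjoint sets $[v\ell_t,v\ell_t+\ell_t/K]$. All remaining intervals are single points. Hence the width is at most $tb+2$.
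\end{proof}

\subsection{Removal of the direct couplings}

Once the width is bounded, the remaining direct couplings can be replaced by charges of alternating sign. This step uses $\alpha>1$.

\begin{lemma}\label{lem:direct}
Every charge system of size $\sigma$ with $\chi$ colors and width at most $w$ is encoded by a charge system of size $O(\sigma)$ with $O(1)$ colors and no direct couplings. The constants depend only on $\alpha$, $\chi$, and $w$.
\end{lemma}

\begin{proof}
Let $a_u\in\{0,\dots,w-1\}$ be the lane of $u$, and let $L\ge2$ be an integer to be chosen. \emph{Position} $i$ on lane $a$ is the site $wi+a$. The \emph{segment} of $u$ consists of the positions $uL,\dots,r(u)L$ on its lane. Different segments on one lane are at least $L$ positions apart.

The first site of the segment represents $x_u$. It inherits the field and the charges of $u$, with the sending charges multiplied by $(wL)^\alpha$. In one new color, the first site of every segment gets the sending charge $1$. For each $J_{uv}\ne0$, the site at position $vL$ in the segment of $u$ gets the receiving charge $J_{uv}|a_u-a_v|^\alpha$ in this color; note that $a_u\ne a_v$. If every segment is constant, these terms sum to $E(x)$ up to an error $2^{O(\sigma)}/L$. For arbitrary configurations they are bounded by $2^{O(\sigma)}$, uniformly in $L$.

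It remains to make the segments constant. Consider one lane, with variable $y_i$ at position $i$. Call $j$ a \emph{link} if $j$ and $j+1$ lie in the same segment, and call the link \emph{broken} if $y_j\ne y_{j+1}$. Choose an integer $K'\ge3$ with $2\sum_{r\ge1}\max\{K'-1,r\}^{-\alpha}\le1/4$, put $\epsilon_j=(-1)^{\lfloor j/K'\rfloor}$, and define
\[
G(y)=\sum_{\substack{j,j'\text{ links}\\ j\equiv j'\ (\mathrm{mod}\ K')}}\epsilon_j\epsilon_{j'}\,\frac{(y_j-y_{j'+1})^2}{|j'+1-j|^\alpha}.
\]
Expanding the squares shows that $G$ consists of fields and of charges in $K'$ colors. Position $j$ sends in color $j\bmod K'$ and receives in color $(j-1)\bmod K'$. The terms with $j=j'$ sum to the number $\nu$ of broken links.

To bound the other terms, partition the links into maximal runs of consecutive $j$ on which $y_j$ is constant. Fix a run $\mathcal R$ and a link $j'$. The terms with $j\in\mathcal R$ vanish unless $y_{j'+1}$ differs from the value on $\mathcal R$. In that case $\mathcal R$ lies on one side of $j'+1$, and the terms with $j\ne j'$ form an alternating sum with monotone moduli. This sum is bounded by $\max\{K'-1,\operatorname{dist}(j'+1,\mathcal R)\}^{-\alpha}$. Summing over $j'$, we see that every run contributes at most $1/4$ in modulus. If the segment of $\mathcal R$ is constant, only distances of at least $L$ occur, and the contribution is $O(L^{1-\alpha})$. A segment with $\nu'\ge1$ broken links contains at most $\nu'+1\le2\nu'$ runs. Consequently,
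\[
|G(y)-\nu|\le\nu/2+O(ML^{1-\alpha}).
\]

We add $WG$ for every lane, with separate colors, and $Wy$ for every unused variable $y$. First choose $W=2^{O(\sigma)}$ so that $W/2$ exceeds by $2$ the range of all previous terms. Then choose $L=2^{O(\sigma)}$ so that the errors $2^{O(\sigma)}/L$ and $O(WML^{1-\alpha})$ sum to at most $1/16$. Multiplying by $2$ gives the encoding.
\end{proof}

\subsection{Gapped chains from charge systems}

The coefficients of a charge system are large, so dividing by them would destroy the constant gap. Instead, we represent a large charge by many unit charges. This step uses $\alpha<2$: as in Dyson's ferromagnet \cite{Dyson}, the coupling between two nearby blocks then grows with their length.

\begin{lemma}\label{lem:chain}
For every $\chi\ge1$ there are constants $q$ and $g\ge1$ and symmetric functions $U,V:\{1,\dots,q\}^2\to[-1,1]$ with the following property. Every charge system of size $\sigma$ with $\chi$ colors, no direct couplings, and $h_*=0$ is encoded, with scale at least $8g$, by a function
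\begin{equation}\label{eq:classical}
\sum_{i=1}^nh_i(s_i)+\sum_{i=1}^{n-1}U(s_i,s_{i+1})+\sum_{i<j}\frac{V(s_i,s_j)}{(j-i)^\alpha},\qquad s\in\{1,\dots,q\}^n,
\end{equation}
where $|h_i|\le g$ and $n=2^{O(\sigma)}$. The constants depend only on $\alpha$ and $\chi$.
\end{lemma}

\begin{proof}
A local state is either the \emph{vacuum} or consists of a \emph{type} and a bit $x$. One type is the \emph{hub}. The other $4\chi+1$ types are \emph{leaves}, labeled by a vector $(e,f)\in\mathbb R^\chi\times\mathbb R^\chi$ that is zero or plus or minus a coordinate vector. We set $V=(e\cdot f'+f\cdot e')xx'$ for two leaves, $V=(x-x')^2$ for a hub and a leaf, and $V=0$ otherwise. We set $U=(x-x')^2$ if neither state is the vacuum, and $U=0$ otherwise.

Let $P$ be a large integer, and put
\[
\gamma=\frac{2-\alpha}{2\alpha},\qquad L=\lceil P^{1+\gamma}\rceil,\qquad P'=\lceil P^{1-\gamma}\rceil,\qquad a=4^{-\sigma}P^2L^{-\alpha}\ge2^{-O(\sigma)}P^{(2-\alpha)/2}.
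\]
The variable $u$ is represented by a block of $P'$ hubs and $2\chi P$ leaves that starts at site $uL+1$. For each of the $2\chi$ charges of $u$, with value $\xi$, exactly $\lfloor2^{-\sigma}|\xi|P\rfloor$ leaves carry the corresponding coordinate vector with the sign of $\xi$. The other leaves carry zero. Each leaf of the block has the on-site energy $ah_ux/(2\chi P)$, where $h_u$ is the field of the charge system. Its modulus is at most $PL^{-\alpha}\le1$. All sites outside the blocks are prescribed to be vacuum.

Since $\alpha>1$, the terms that involve any one site have bounded total modulus. A constant on-site penalty for deviating from the prescribed type, or from the vacuum, therefore ensures that correcting such a deviation lowers the energy by at least $1$. This determines $g$, and we need only consider configurations without deviations.

Suppose that the bits in some block are not constant. Choose a bit value such that the fractions $p$ of leaves and $p'$ of hubs that differ from it satisfy $p+p'\le1$, and set all bits in the block to this value. If this changes $N_0$ sites, the number of disagreeing hub--leaf pairs before the change was
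\[
2\chi PP'(p+p'-2pp')\ge\chi PP'(p+p')\ge P'N_0/2 .
\]
The hub--leaf energy within the block thus decreases by at least $cN_0P^{1-\alpha-\gamma}$. Leaves in the same block do not interact, because $e_u^cf_u^c=0$. The on-site terms and the interactions with other blocks change by at most
\[
2^{O(\sigma)}N_0PL^{-\alpha}\le2^{O(\sigma)}N_0P^{1-\alpha-\alpha\gamma}.
\]
As $\alpha>1$, the decrease dominates for a sufficiently large $P=2^{O(\sigma)}$. In addition, the terms $U$ decrease by at least $1$. The original configuration therefore lies at least $1$ above the minimum.

Finally, suppose that block $u$ has the constant bit $x_u$ for every $u$. Then \eqref{eq:classical}, divided by $a$, differs from $E(x)$ by at most $2^{O(\sigma)}(1/P+P/L+P'/P)$. The three terms account for the rounding of the charges, the extent of the blocks, and the hub--leaf interactions between different blocks. A sufficiently large $P=2^{O(\sigma)}$ makes this at most $1/16$ and also gives $a\ge8g$.
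\end{proof}

\subsection{The lower bound}

The \emph{randomized exponential time hypothesis} states that, for some $\epsilon>0$, no bounded-error randomized algorithm decides 3-SAT on $N$ variables in time $O(2^{\epsilon N})$. By the reductions of Impagliazzo, Paturi, and Zane \cite{IPZ}, it implies that no such algorithm computes the independence number of graphs on $N$ vertices in time $2^{o(N)}$.

We also use the isolation lemma \cite{MVV}. It states that if the elements of a set of size $N$ receive independent uniform weights from $\{1,\dots,R\}$, then a given nonempty family of subsets has a unique member of minimum weight with probability at least $1-N/R$.

\begin{theorem}\label{thm:lower}
For every rational $\alpha\in(1,2)$ there are $q$, $\Delta>0$, and fixed diagonal two-site operators $U,V$, symmetric under exchange of the sites, with the following property. Consider the gapped chains
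\[
H=\sum_ih_i+\sum_iU_{i,i+1}+\sum_{i<j}\frac{V_{ij}}{(j-i)^\alpha}
\]
with gap at least $\Delta$ and diagonal $h_i$ of norm at most one. Under the randomized exponential time hypothesis, no bounded-error randomized algorithm with running time
\[
\exp\big(o(\log^3n/(\log\log n)^{10})\big)
\]
computes $E_0$ to within an additive error $1$ for all these chains. The same holds for computing a unit MPS within distance $1/2$ of the ground state, up to a phase.
\end{theorem}

\begin{proof}
Given a graph on $N$ vertices, choose independent uniform weights $w_u\in\{1,\dots,10N\}$, put $Z=10N^2+1$, and define
\[
E(x)=\sum_u(w_u-Z)x_u+2Z\sum_{\text{edges }uv}x_ux_v .
\]
The minimizers of $E$ are the maximum independent sets of least weight, and the independence number equals $\lceil-\min E/Z\rceil$. Since $E$ takes integer values, it is isolated with probability at least $9/10$. It is a charge system without colors, of size $O(\log N)$ and width at most $N$.

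Choose an odd $m_0=\Theta((N\log N)^{1/3})$ with $m_0^2\lfloor m_0/\log_2m_0\rfloor\ge N$. We apply Lemma~\ref{lem:width} three times, with the parameters in the following table. The size bounds $m_1$ and $m_2$ are chosen to be odd and at least $m_0+2$.
\[
\begin{array}{c|c|c||c|c}
m&t&b&\text{new width at most}&\text{new size}\\ \hline
m_0&\lfloor m_0/\log_2m_0\rfloor&m_0&m_0^2&m_1=O(m_0\log m_0)\\
m_1&1&m_0&m_0+2&m_2=O(m_0\log^2m_0)\\
m_2&1&1&3&O(m_0\log^3m_0)
\end{array}
\]
The result has $6K$ colors. We then apply Lemma~\ref{lem:direct}, subtract the known constant term, and apply Lemma~\ref{lem:chain}. The number of colors depends only on $\alpha$, and so do $q$, $g$, $U$, and $V$. After padding with vacuum sites,
\[
\log n=\Theta(m_0\log^3m_0),\qquad\text{and hence}\qquad\log^3n/(\log\log n)^{10}=\Theta(N).
\]
The construction takes time $\mathrm{poly}(n)=2^{o(N)}$.

Dividing \eqref{eq:classical} by $g$ gives a diagonal Hamiltonian of the stated form. It is an instance of \eqref{eq:H} with $\kappa=q$, where $A^{(c)}$ is the projector onto the local state $c$ and $B^{(c)}$ is the diagonal operator $V(c,\cdot)/g$. If $E$ is isolated, its ground state is unique and its gap is at least $\Delta=1/g$.

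An approximation of $E_0$ to within $1$ determines the integer $\min E$. Indeed, in the units of $E$, the five encodings contribute an error of at most $\frac18(1+\frac12+\frac14+\cdots)=\frac14$, and the error in $E_0$ contributes at most $\frac18$. An algorithm as in the statement, stopped after its time bound, would therefore compute the independence number in time $2^{o(N)}$ with probability at least $\frac9{10}\cdot\frac23=\frac35$. Taking the majority of a constant number of independent runs contradicts the hypothesis.

Finally, the ground state is a standard basis vector. A unit MPS within distance $1/2$ of it gives this vector probability more than $3/4$. The single-site marginals of the MPS then identify the ground state, and hence $E_0$.
\end{proof}

\begin{remark}
For $1<\alpha<2$ and under the randomized exponential time hypothesis, Theorems~\ref{thm:upper} and~\ref{thm:lower} show that the optimal cost is $\exp((\log n)^{3+o(1)})$, provided that $q$, $\kappa$, and $1/\Delta$ are sufficiently large constants. The local dimension of the hard instances is large, and we have not attempted to optimize it or the power of $\log\log n$. Our results leave open whether the lower bound holds for chains of qubits, and whether polynomial time is attainable at $\alpha=2$.
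\end{remark}

\end{document}
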